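\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{corollaryB*}{Corollary B}
\newtheorem*{theoremC*}{Theorem C}
\newtheorem*{theoremD*}{Theorem D}
\newtheorem*{corollaryE*}{Corollary E}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\fa}{\mathfrak{a}}

\title{On birational rigidity of algebraic tori of type $\mathrm{E}_8$}
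\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Every field in this paper has characteristic zero.}

\begin{document}

\begin{abstract}
We prove that a generic maximal torus in a group of type $\mathrm{E}_8$ is birationally superrigid. Thus it is not ruled, its function field determines it among all tori, and its birational selfmaps are generated by translations and the inversion. We obtain birationally superrigid tori over $\QQ$ in all dimensions divisible by $8$. We also show that the inversion is the only non-trivial birational selfmap of the complex group $\mathrm{E}_8$ that commutes with conjugation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{section:intro}

\subsection{Birational geometry of tori}
An algebraic torus $T$ over a field $\Bbbk$ is encoded by its character lattice $M$ together with the image of the Galois group in $\mathrm{GL}(M)$, called the \emph{splitting group} of $T$. One can read off the stable birational type of $T$ from these data \cite{CTS,Vos}. Much less is known about the birational type itself. Tori of dimension at most $2$ are rational \cite{Vos}, and rational three-dimensional tori were classified in \cite{Kun}. In dimension $4$, even rationality is not fully understood, see \cite{HY,Lemire}.

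The birational type of a variety is completely under control in the following situation.

\begin{definition}[{cf. \cite{CS,Kollar}}]
\label{definition:rigid}
Let $X$ be a Fano variety over $\Bbbk$ with terminal singularities and $\mathrm{rk}\,\mathrm{Cl}(X)=1$. It is \emph{birationally superrigid} if every birational map over $\Bbbk$ from $X$ to a Mori fiber space is an isomorphism. We use the same term for any variety birational to such an $X$. For a finite group $G\subset\mathrm{Aut}(X)$, one defines $G$-birational superrigidity by using $\mathrm{Cl}(X)^G$, equivariant maps and $G$-Mori fiber spaces.
\end{definition}

\begin{question}
\label{question:main}
Can a maximal torus of a simple algebraic group be birationally superrigid?
\end{question}

The closest results concern toric varieties in two other settings. A sextic del Pezzo surface of Picard rank $1$ is birationally superrigid if it has no closed points of degree less than $6$, see \cite{Isk}. Certain toric Fano threefolds are $G$-birationally superrigid for groups $G$ that contain a large subgroup of the torus \cite{CDK}. In both settings, the hypothesis serves to rule out invariant subvarieties of small degree. No such hypothesis is available for a torus: it is unirational, so its $\Bbbk$-points are dense, and through each of them there passes a rational curve defined over $\Bbbk$. We know of no published example of a birationally superrigid torus.

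We say that a torus is \emph{of type $\mathrm{E}_8$} if its character lattice is the root lattice $\mathrm{E}_8$ and its splitting group is the whole Weyl group $W=W(\mathrm{E}_8)$. The generic maximal torus of a group of type $\mathrm{E}_8$ has this property \cite{Vos}. By Hilbert's irreducibility theorem, every group of type $\mathrm{E}_8$ over a number field contains such tori; see \cite{JKZ} for an explicit example over $\QQ$. They are not stably rational by \cite{CK}. Our main result answers Question~\ref{question:main} in the affirmative.

\begin{theoremA*}
Let $T$ be a torus of type $\mathrm{E}_8$ over $\Bbbk$, and let $U$ be a $T$-torsor, for instance $U=T$. Then $U$ is an open subset of a birationally superrigid Fano variety of anticanonical degree $40320$.
\end{theoremA*}

\begin{corollaryB*}
In the notation of Theorem~A, the following assertions hold.
\begin{enumerate}
\item There is no dominant rational map $U\dasharrow S$ with $0<\dim S<8$ whose general fibers are uniruled. In particular, $U$ is not ruled.
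\item Every birational map from $U$ to a torsor under any torus is an isomorphism. In particular, a torus birational to $T$ is isomorphic to $T$ as an algebraic group.
\item One has $\mathrm{Bir}(T)=T(\Bbbk)\rtimes\{\pm1\}$.
\end{enumerate}
\end{corollaryB*}

Theorem~A extends to Weil restrictions of scalars.

\begin{theoremC*}
Let $\Bbbk'/\Bbbk$ be a field extension of degree $n$, let $T'$ be a torus of type $\mathrm{E}_8$ over $\Bbbk'$, and put $T=R_{\Bbbk'/\Bbbk}T'$. If the splitting group of $T$ contains $W^n$, then every $T$-torsor is birationally superrigid.
\end{theoremC*}

Again by Hilbert's irreducibility theorem, such a torus $T'$ exists for each extension of number fields. Hence there are birationally superrigid tori of dimension $8n$ over $\QQ$ for all $n\geqslant 1$.

Our proof also works for group actions. Let $\TT$ be the complex torus with character lattice $\mathrm{E}_8$, and let $X\supset\TT$ be the toric Fano variety whose rays are spanned by the $240$ roots. In contrast to \cite{CDK}, the next theorem makes no assumption on $G\cap\TT$.

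\begin{theoremD*}
If a finite subgroup $G\subset\TT\rtimes W$ surjects onto $W$, then $X$ is $G$-birationally superrigid. The subgroup $W\subset\mathrm{Bir}(\TT)\simeq\mathrm{Bir}(\mathbb{P}^8)$ is its own normalizer.
\end{theoremD*}

The Cayley transform provides classical groups such as $\mathrm{SO}_n$ with many birational selfmaps that commute with conjugation. The group $\mathrm{E}_8$ has no Cayley transform \cite{LPR}. Theorem~D gives a much stronger statement.

\begin{corollaryE*}
A birational selfmap of the complex algebraic group $\mathrm{E}_8$ that commutes with conjugation is either $g\mapsto g$ or $g\mapsto g^{-1}$.
\end{corollaryE*}

\begin{remark}
Among the generic tori of simple groups, we treat only type $\mathrm{E}_8$. The root systems $\mathrm{E}_6$ and $\mathrm{E}_7$ have minuscule weights, our estimates fail for them, and we do not know whether their generic tori are birationally superrigid. Also, since tori of type $\mathrm{E}_8$ are not stably rational, Theorem~A has no bearing on Voskresenskii's conjecture that stably rational tori are rational.
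\end{remark}

\subsection{The method}
We compare a lower bound for the degrees of invariant subvarieties with an upper bound for the degrees of non-klt loci that comes from Nadel's vanishing theorem. Cheltsov, Mangolte and Shramov \cite{CMS} proved in this way that $\mathbb{P}^7$ is birationally superrigid with respect to $W/\{\pm1\}$. Their lower bound comes from pushing a subvariety forward to the quotient by the reflection group. A similar use of vanishing appears in \cite{Zhuang}.

We need a variant of their degree bound. A subvariety of $T$ defined over $\Bbbk$ is usually not $W$-invariant, and it may map birationally onto its image in the quotient by $W$. However, its tropicalization in the sense of Bieri and Groves \cite{BG} is $W$-invariant, which allows us to count valuations instead of points. For the upper bounds we pull back by the multiplication maps of the torus, cf.~\cite{Fujino}. The passage to Theorem~C follows Pukhlikov's argument for direct products \cite{Puk}.

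\medskip
\noindent
\textbf{Plan of the paper.}
Section~\ref{section:preliminaries} contains the Noether--Fano criterion and a description of the variety $X$. In Section~\ref{section:singularities}, we bound singularities of Laurent polynomials without using any symmetry. In Section~\ref{section:degrees}, we bound degrees of invariant subvarieties from below. These bounds are combined in Section~\ref{section:technical}. The results stated above are deduced in Section~\ref{section:proofs}.

\medskip
\noindent
\textbf{Notation.}
The letter $\KK$ stands for an algebraically closed field. Given a lattice $M$, we write $x^u$ for the monomial in $\KK[M]$ with exponent $u\in M$. The log discrepancy of a prime divisor $E$ over a variety $Y$ is $A_Y(E)$. Multiplier ideals are denoted by $\mathcal{J}$; we follow \cite[Chapter~9]{Laz}.

\section{Preliminaries}
\label{section:preliminaries}

We will use the following standard criterion, cf. \cite[Corollary~3.3.3]{CS} and \cite{Kollar}. We recall the proof to make it clear that the ground field is arbitrary. The group $G$ may be trivial.

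\begin{lemma}
\label{lemma:NF}
Let $X$ be a terminal Fano variety over $\Bbbk$ acted on by a finite group $G$, with $\mathrm{rk}\,\mathrm{Cl}(X)^G=1$. Suppose that $(X,\frac{1}{\mu}\mathcal{M})$ is canonical for every $G$-invariant mobile linear system $\mathcal{M}\sim_{\QQ}-\mu K_X$ defined over $\Bbbk$, where $\mu>0$. Then $X$ is $G$-birationally superrigid. Moreover, $X$ has no equivariant rational fibration with uniruled fibers over a base of positive dimension.
\end{lemma}

\begin{proof}
Let $\chi\colon X\dasharrow Y$ be an equivariant dominant map to a projective variety of positive dimension. Take an equivariant resolution $p\colon V\to X$, $q\colon V\to Y$ of this map, an invariant very ample linear system $\mathcal{H}$ on $Y$, and put $\mathcal{M}=p_*q^*\mathcal{H}$. By assumption,
$$
K_V+\frac{1}{\mu}q^*\mathcal{H}\sim_{\QQ}E,
$$
where $E$ is effective and $p$-exceptional. Restricting to a general fiber of $q$, we see that this fiber is not uniruled. This proves the last assertion.

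It remains to consider the case when $\chi$ is birational and $Y$ is a terminal Fano variety with $\mathrm{rk}\,\mathrm{Cl}(Y)^G=1$. Then $E\sim_{\QQ}q^*(K_Y+\frac{1}{\mu}\mathcal{H})+F$, where $F$ is an effective $q$-exceptional divisor whose support contains all $q$-exceptional divisors. The Iitaka dimension of $E$ is zero, so $K_Y+\frac{1}{\mu}\mathcal{H}\sim_{\QQ}0$ and $E=F$. Hence each $q$-exceptional divisor is $p$-exceptional. Both $p$ and $q$ have $\mathrm{rk}\,\mathrm{Cl}(V)^G-1$ orbits of exceptional divisors. Thus $\chi$ is an isomorphism in codimension one between Fano varieties, so it is an isomorphism.
\end{proof}

Let $\Lambda$ be the root lattice $\mathrm{E}_8$, identified with its dual by the scalar product. Fix simple roots $\alpha_1,\ldots,\alpha_8$, and let $\omega_1,\ldots,\omega_8$ be the dual basis. Write the highest root as $\theta=\sum m_i\alpha_i$. The numbers $m_i$ are shown on the Dynkin diagram (see \cite{Bou}):
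\begin{equation}
\label{equation:marks}
\begin{array}{ccccccccccccc}
2&-&3&-&4&-&5&-&6&-&4&-&2\\
&&&&&&&&|&&&&\\
&&&&&&&&3&&&&
\end{array}
\end{equation}
One has $-1\in W$ and $|W|=696729600=8!\,m_1\cdots m_8$. Consider the centrally symmetric polytope
$$
Q=\big\{u\in\Lambda_{\RR}\ \big\vert\ \langle u,\alpha\rangle\leqslant 1\ \text{for every root}\ \alpha\big\}.
$$

\begin{lemma}
\label{lemma:lattice}
The following assertions hold.
\begin{itemize}
\item[(i)] The volume of $Q$ is $1$, and $\omega_i\in m_iQ$ for all $i$.
\item[(ii)] The origin is the only point of $\Lambda$ in the interior of $2Q$.
\item[(iii)] For every non-zero $v\in\Lambda$, the convex hull of $Wv$ contains a root.
\end{itemize}
\end{lemma}

\begin{proof}
The dominant chamber meets $Q$ in the simplex with vertices $0$ and $\omega_i/m_i$, whose volume is $1/|W|$. This gives (i). If $v\in\Lambda$ is non-zero and dominant, then $\langle v,\theta\rangle=\sum m_i\langle v,\alpha_i\rangle\geqslant 2$. This gives (ii).

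If $v\ne 0$ is not a root, use (ii) to find a root $\alpha$ with $\langle v,\alpha\rangle\geqslant 2$. The vector $v-\alpha$ is non-zero, is shorter than $v$, and lies on the segment joining $v$ to its reflection in $\alpha$. Now (iii) follows by induction on $\langle v,v\rangle$.
\end{proof}

Put $\TT=\mathrm{Spec}\,\KK[\Lambda]$. Let $X\supset\TT$ be the toric variety whose fan consists of the cones over the faces of the convex hull of the roots. It is a Fano variety with anticanonical polytope $Q$, so $(-K_X)^8=8!$. The only lattice points in this convex hull are its vertices and the origin, so $X$ is terminal. By Lemma~\ref{lemma:lattice}(ii), we have $Q\cap\Lambda=\{0\}$, that is,
\begin{equation}
\label{equation:h0}
h^0\big(X,\mathcal{O}_X(-K_X)\big)=1.
\end{equation}

Fix a smooth projective toric variety $\widetilde{X}$ whose fan refines both the fan of $X$ and the fan of Weyl chambers. Let $L$ be the pull-back to $\widetilde{X}$ of the toric boundary of $X$. This is a nef and big $\QQ$-divisor with polytope $Q$. For a closed subvariety $Z\subset\TT$ of pure dimension $k$, with closure $\overline{Z}\subset\widetilde{X}$, we put
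$$
\deg(Z)=L^k\cdot\overline{Z}.
$$

The next definition lets us treat Galois groups and finite groups of automorphisms at the same time.

\begin{definition}
\label{definition:full}
A \emph{semilinear automorphism} of $\KK[M]$ is a ring automorphism $\gamma$ with $\gamma(\KK)=\KK$. It sends $x^u$ to a scalar multiple of $x^{\bar\gamma(u)}$ for some $\bar\gamma\in\mathrm{GL}(M)$, which we call the \emph{linear part} of $\gamma$. A group of semilinear automorphisms of $\KK[\Lambda^n]$ is \emph{full} if the linear parts of its elements form the group $W^n$.
\end{definition}

\section{Singularities of Laurent polynomials}
\label{section:singularities}

Let $M$ be a lattice of rank $d$, and let $E$ be a prime divisor over a complete toric variety $Y$ with character lattice $M$ and boundary $\partial Y$. Denote by $a(E)$ the log discrepancy of $E$ for the pair $(Y,\partial Y)$. It does not depend on $Y$. Define a vector $v_E$ in the dual lattice by $\langle u,v_E\rangle=\ord_E(x^u)$. Then $v_E=0$ if and only if the center of $E$ meets the torus, and in this case $a(E)=A_Y(E)$.

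The following lemma is a toric analogue of the bound of Ein and Lazarsfeld for singularities of pluri-theta divisors \cite{EL}.

\begin{lemma}
\label{lemma:lct}
Let $f\in\KK[M]$ be a non-zero Laurent polynomial with Newton polytope $\Delta$. Let $\lambda>0$ be a rational number such that $\lambda(\Delta-\Delta)\cap M=\{0\}$. Then for every $E$ one has
$$
\lambda\Big(\ord_E(f)-\min_{u\in\Delta}\langle u,v_E\rangle\Big)\leqslant a(E).
$$
\end{lemma}

\begin{proof}
Choose $Y$ smooth and projective such that $\Delta$ is the polytope of a nef toric divisor $D_\Delta$, and put $D=\mathrm{div}(f)+D_\Delta$. The coefficients of $f$ at the vertices of $\Delta$ are non-zero, so $D$ avoids the torus fixed points. Hence it contains no torus orbit. The left hand side of the required inequality is $\lambda\ord_E(D)$. Thus we must show that $(Y,\partial Y+\lambda D)$ is log canonical.

Let $m$ be a large integer with $m\lambda\in\mathbb{Z}$, and let $[m]\colon Y\to Y$ be the extension of the $m$-th power map. Then $\lambda[m]^*D\sim_{\QQ}m\lambda D_\Delta$. Put $\mathcal{J}_m=\mathcal{J}(Y,\lambda[m]^*D)$, and fix a very ample toric divisor $H$ with polytope $P$. By \cite[Proposition~9.4.26]{Laz}, the sheaf
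$$
\mathcal{O}_Y\big(-\partial Y+m\lambda D_\Delta+(d+1)H\big)\otimes\mathcal{J}_m
$$
is globally generated. Its sections are Laurent polynomials with exponents in $m\lambda\Delta+(d+1)P$. The kernel of $[m]$ preserves the space of sections, so this space is spanned by polynomials whose exponents lie in a single coset of $mM$. If two such exponents differ by $mu$, then
$$
u\in\lambda(\Delta-\Delta)+\frac{d+1}{m}(P-P),
$$
which forces $u=0$ for large $m$. So the space of sections is spanned by monomials, and $\mathcal{J}_m$ is torus invariant. Its zero locus lies in the support of $[m]^*D$, which contains no orbit. Therefore $\mathcal{J}_m=\mathcal{O}_Y$, that is, the pair $(Y,\lambda[m]^*D)$ is klt.

We have $K_Y=[m]^*\big(K_Y+(1-\frac{1}{m})\partial Y\big)$. Hence $\big(Y,(1-\frac{1}{m})\partial Y+\lambda D\big)$ is klt by \cite[Proposition~5.20]{KM}. It remains to let $m\to\infty$.
\end{proof}

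\begin{corollary}
\label{corollary:lct}
Suppose that the Newton polytope $\Delta$ of a non-zero $f\in\KK[\Lambda^n]$ lies in a translate of $\mu Q^n$. Then for every $E$ one has
$$
\ord_E(f)\leqslant\mu a(E)+\min_{u\in\Delta}\langle u,v_E\rangle.
$$
In particular, the pair $(\TT^n,\frac{1}{\mu}\mathrm{div}(f))$ is log canonical.
\end{corollary}

\begin{proof}
We have $\Delta-\Delta\subset 2\mu Q^n$. By Lemma~\ref{lemma:lattice}(ii), we can apply Lemma~\ref{lemma:lct} with any positive rational $\lambda<1/\mu$.
\end{proof}

Next we bound the size of the non-klt locus of a divisor of larger degree.

\begin{lemma}
\label{lemma:upper}
Let $D\sim_{\QQ}tL$ be an effective $\QQ$-divisor on $\widetilde{X}$. Fix $1\leqslant c\leqslant 7$, and let $Z$ be the union of the irreducible components of codimension $c$ of the zero locus of $\mathcal{J}(D)$ in $\TT$. Then
$$
\deg(Z)\leqslant\frac{8!}{c!}\,t^c.
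$$
\end{lemma}

\begin{proof}
Put $k=8-c$. Fix rational numbers $s>t$ and $\varepsilon>0$. Let $m$ be a positive integer such that $msQ$ and $m\varepsilon Q$ are lattice polytopes. The map $[m]\colon\widetilde{X}\to\widetilde{X}$ has degree $m^8$, it is \'etale over $\TT$, and $[m]^*L=mL$. Put $D_m=[m]^*D$. Then $Z_m=[m]^{-1}(Z)$ is a union of components of the zero locus of $\mathcal{J}(D_m)$ in $\TT$, and $(mL)^k\cdot\overline{Z}_m=m^8\deg(Z)$.

Let $Y$ be the intersection of $k$ general members of the base point free linear system $|m\varepsilon L|$. It is a smooth variety of dimension $c$, the divisor $L\vert_Y$ is nef and big, and
$$
\mathcal{J}(Y,D_m\vert_Y)=\mathcal{J}(D_m)\cdot\mathcal{O}_Y
$$
by \cite[Example~9.5.9]{Laz}. The set $Y\cap Z_m$ consists of $\varepsilon^km^8\deg(Z)$ points, each of which is an isolated zero of this ideal. Since $s>t$, Nadel's theorem \cite[Theorem~9.4.8]{Laz} gives
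$$
H^1\big(Y,\mathcal{O}_Y(K_Y+msL)\otimes\mathcal{J}(Y,D_m\vert_Y)\big)=0.
$$
Hence these points impose independent conditions on the sections of $K_Y+msL$. By the Kawamata--Viehweg theorem, adjunction and the Koszul resolution of $\mathcal{O}_Y$, we obtain
$$
\varepsilon^km^8\deg(Z)\leqslant\chi(Y,K_Y+msL)=\sum_{j=0}^k(-1)^{k-j}\binom{k}{j}\chi\big(\widetilde{X},K_{\widetilde{X}}+m(s+j\varepsilon)L\big).
$$
Divide by $m^8$ and let $m\to\infty$. Since $L^8=8!$, this gives
$$
\deg(Z)\leqslant\frac{1}{\varepsilon^k}\sum_{j=0}^k(-1)^{k-j}\binom{k}{j}(s+j\varepsilon)^8.
$$
As $\varepsilon\to0$, the right hand side tends to the $k$-th derivative of $s^8$, which is $\frac{8!}{c!}s^c$. Finally, let $s\to t$.
\end{proof}

\begin{lemma}
\label{lemma:points}
Let $D\sim_{\QQ}tL$ be an effective $\QQ$-divisor on $\widetilde{X}$ with $t<2$, and let $P\in\TT$ be an isolated zero of $\mathcal{J}(D)$. Then the stalk of $\mathcal{J}(D)$ at $P$ is the maximal ideal $\mathfrak{m}_P$.
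\end{lemma}

\begin{proof}
Put $D'=D+\lceil 2L\rceil-2L$. This divisor coincides with $D$ on $\TT$, and $\lceil 2L\rceil-D'\sim_{\QQ}(2-t)L$ is nef and big. By Nadel's theorem, the colength of $\mathcal{J}(D')$ at $P$ is at most $h^0(\widetilde{X},-\partial\widetilde{X}+\lceil 2L\rceil)$. The divisor $-\partial\widetilde{X}+\lceil 2L\rceil$ pushes forward to $\partial X$, so this number is at most $1$ by \eqref{equation:h0}.
\end{proof}

\section{Degrees of invariant subvarieties}
\label{section:degrees}

In this section, $\Gamma$ is a full group of semilinear automorphisms of $\KK[\Lambda]$, and $Z\subset\TT$ is a non-empty $\Gamma$-invariant closed subvariety of pure dimension $k$, where $1\leqslant k\leqslant 7$. It may be reducible. For $J\subset\{1,\ldots,8\}$, let $W_J\subset W$ be the subgroup generated by the reflections in $\alpha_j$ with $j\in J$, and put
$$
\rho(J)=\frac{1}{|W_J|}\prod_{j\in J}m_j.
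$$

\begin{proposition}[{cf. \cite[\S8]{CMS}}]
\label{proposition:lower}
There is a subset $J$ with $|J|=8-k$ such that $\deg(Z)\geqslant 8!\,\rho(J)$.
\end{proposition}

\begin{proof}
Let $\mathcal{V}$ be the set of real valuations, trivial on $\KK$, of the function fields of the components of $Z$. To $\nu\in\mathcal{V}$ we attach the vector $p_\nu\in\Lambda_{\RR}$ given by $\nu(x^u)=-\langle u,p_\nu\rangle$. The group $\Gamma$ acts on $\mathcal{V}$, so the set of all vectors $p_\nu$ is $W$-invariant.

On one component of $Z$, choose $k$ algebraically independent monomials. Assign to them real values that are linearly independent over $\QQ$, and extend the resulting valuation to the function field of this component. The corresponding vector $p$ has the property that the $\QQ$-vector space $\langle\Lambda_{\QQ},p\rangle\subset\RR$ has dimension $k$. Applying an element of $\Gamma$, we may assume that $p$ is dominant. So
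$$
p=\sum_{i\in S}a_i\omega_i
$$
for some set of indices $S$ and real numbers $a_i>0$. The numbers $a_i$ span $\langle\Lambda_{\QQ},p\rangle$. The Gram matrix of the vectors $\omega_i$ with $i\in S$ is rational and invertible, so the numbers $\langle\omega_i,p\rangle$ with $i\in S$ span the same space. Choose $I\subset S$ such that $\langle\omega_i,p\rangle$, $i\in I$, form a basis, and let $J$ be the complement of $I$ in $\{1,\ldots,8\}$. Then $|J|=8-k$. The stabilizer of $p$ is generated by the reflections in $\alpha_j$ with $j\notin S$, so
\begin{equation}
\label{equation:orbit}
|Wp|\geqslant\frac{|W|}{|W_J|}.
\end{equation}

For $i\in I$, put $F_i=\sum_{u\in W\omega_i}x^u$, and consider the morphism $\varphi=(F_i)_{i\in I}\colon Z\to\mathbb{A}^k$. We claim that its general fiber has at least $|Wp|$ points.

Let $i\in I$ and $u\in W\omega_i$ with $u\ne\omega_i$. Then $\omega_i-u$ is a non-negative combination of simple roots. The coefficient of $\alpha_i$ in it is $\langle\omega_i,\omega_i-u\rangle$, which is positive because $u$ and $\omega_i$ have the same length. Since $\langle\alpha_i,p\rangle=a_i>0$, we get $\langle u,p\rangle<\langle\omega_i,p\rangle$. Therefore, if $\nu\in\mathcal{V}$ and $p_\nu\in Wp$, then exactly one term of $F_i$ has the smallest value under $\nu$, and
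$$
\nu(F_i)=-\langle\omega_i,p\rangle.
$$
These $k$ numbers are linearly independent over $\QQ$ and do not depend on $\nu$. It follows that the component of $Z$ carrying $\nu$ dominates $\mathbb{A}^k$, and that all such $\nu$ restrict to one and the same monomial valuation of $\KK(\mathbb{A}^k)$. Thus this valuation has at least $|Wp|$ distinct extensions to the function fields of the components that dominate $\mathbb{A}^k$. The number of extensions of a valuation to a finite field extension does not exceed the degree. This proves the claim.

Let $D_i$ be the base point free toric divisor on $\widetilde{X}$ whose polytope is the convex hull of $W\omega_i$. This polytope contains the origin, so a fiber of $\varphi$ is cut out on $Z$ by members of the linear systems $|D_i|$, $i\in I$. The number of its isolated points is at most $\big(\prod_{i\in I}D_i\big)\cdot\overline{Z}$, see \cite[\S12.2]{Fulton}. By Lemma~\ref{lemma:lattice}(i), the divisor $m_iL-D_i$ is effective. It is supported on the boundary, which contains no component of $\overline{Z}$. Since $L$ and all $D_i$ are nef, we can replace the factors $D_i$ by $m_iL$ one at a time, and obtain
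$$
|Wp|\leqslant\Big(\prod_{i\in I}D_i\Big)\cdot\overline{Z}\leqslant\deg(Z)\prod_{i\in I}m_i.
$$
Now use \eqref{equation:orbit} and the equality $|W|=8!\,m_1\cdots m_8$.
\end{proof}

\begin{corollary}
\label{corollary:lower}
One has
$$
\deg(Z)\geqslant\left\{\begin{aligned}
&40320&&\text{if $k\geqslant4$},\\
&15120&&\text{if $k=3$},\\
&2240&&\text{if $k=2$},\\
&240&&\text{if $k=1$}.
\end{aligned}\right.
$$
\end{corollary}

\begin{proof}
The number $\rho(J)$ is multiplicative over the connected components of the subdiagram $J$. For connected subdiagrams of \eqref{equation:marks} with at most six vertices, the smallest values are as follows.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
\text{type of }J&\mathrm{A}_1&\mathrm{A}_2&\mathrm{A}_3&\mathrm{A}_4&\mathrm{D}_4&\mathrm{A}_5&\mathrm{D}_5&\mathrm{A}_6&\mathrm{D}_6&\mathrm{E}_6\\
\hline
\min\prod m_j&2&6&24&120&360&720&720&2160&4320&2880\\
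|W_J|&2&6&24&120&192&720&1920&5040&23040&51840\\
\min\rho(J)&1&1&1&1&\frac{15}{8}&1&\frac{3}{8}&\frac{3}{7}&\frac{3}{16}&\frac{1}{18}
\end{array}
$$
So $\rho(J)\geqslant1$ if $|J|\leqslant4$, while $\rho(J)\geqslant\frac38$ if $|J|=5$, and $\rho(J)\geqslant\frac1{18}$ if $|J|=6$. Together with Proposition~\ref{proposition:lower}, this settles the case $k\geqslant2$.

Let $k=1$. Each branch of $\overline{Z}$ at the boundary gives a non-zero vector of $\Lambda$, which records the orders of the monomials along this branch. These vectors form a non-empty $W$-invariant set. The largest proper parabolic subgroup of $W$ is $W(\mathrm{E}_7)$, of index $240$, so there are at least $240$ such branches. A branch with vector $v$ contributes $\max_{u\in Q}\langle u,v\rangle$ to $L\cdot\overline{Z}$, and this number is at least $1$ by Lemma~\ref{lemma:lattice}(iii).
\end{proof}

\section{Proof of the main technical result}
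\label{section:technical}

The goal of this section is the following theorem.

\begin{theorem}
\label{theorem:technical}
Let $\mu>0$ be rational, and let $b\in\Lambda^n_{\QQ}$. Let $V\subset\KK[\Lambda^n]$ be a non-zero vector space of Laurent polynomials with exponents in $\mu Q^n+b$ that have no common non-invertible factor. Suppose that the ideal $\fa$ generated by $V$ is invariant under a full group $\Gamma$. Then
\begin{equation}
\label{equation:canonical}
\ord_E(\fa)\leqslant\mu\big(A_{\TT^n}(E)-1\big)
\end{equation}
for every prime divisor $E$ over $\TT^n$.
\end{theorem}

We begin with the case $n=1$. For a rational number $t>0$, let $N_t\subset\TT$ be the zero locus of the multiplier ideal $\mathcal{J}(\fa^{t/\mu})$. It is $\Gamma$-invariant, and it contains the center of every divisor $E$ with $t\ord_E(\fa)\geqslant\mu A_{\TT}(E)$. Choose an integer $r>t/\mu$ and general elements $f_1,\ldots,f_r\in V$, and put
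$$
D_t=tL+\frac{t}{r\mu}\sum_{i=1}^r\mathrm{div}\big(x^{-b}f_i\big).
$$
This is an effective $\QQ$-divisor on $\widetilde{X}$ with $D_t\sim_{\QQ}tL$. On $\TT$ we have $\mathcal{J}(D_t)=\mathcal{J}(\fa^{t/\mu})$, see \cite[Proposition~9.2.26]{Laz}.

\begin{lemma}
\label{lemma:codim-2}
If $t<2$, then $N_t$ has codimension at least $3$.
\end{lemma}

\begin{proof}
The set $N_t$ lies in the zero locus of $\fa$, which contains no divisors. Let $Z$ be the union of its components of codimension $2$, and suppose that $Z\ne\varnothing$.

Let $M_1,M_2\subset\widetilde{X}$ be the closures of the divisors in $\TT$ given by two general elements of $V$. They have no common components. At the generic point of each component of $Z$, the log canonical threshold of $\fa$ is at most $t/\mu$. By Corti's inequality (see \cite[Theorem~3.1]{Corti} and \cite{dFEM}), each component of $\overline{Z}$ appears in the cycle $M_1\cdot M_2$ with coefficient at least $4\mu^2/t^2$.

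Each $\mu L-M_i$ is $\QQ$-linearly equivalent to an effective divisor supported on the boundary. Since $L$ is nef, we get
$$
\frac{4\mu^2}{t^2}\deg(Z)\leqslant L^6\cdot M_1\cdot M_2\leqslant\mu L^7\cdot M_2\leqslant\mu^2L^8.
$$
Thus $\deg(Z)<8!=40320$, contrary to Corollary~\ref{corollary:lower}.
\end{proof}

\begin{lemma}
\label{lemma:finite}
The set $N_{3/2}$ is finite.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:codim-2}, it is enough to exclude components of dimension $k$ with $1\leqslant k\leqslant5$. Their union $Z$ is $\Gamma$-invariant. If it is non-empty, then Lemma~\ref{lemma:upper} applied to $D_{3/2}$ and Corollary~\ref{corollary:lower} give the following bounds.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
k&5&4&3&2&1\\
\hline
\deg(Z)\leqslant&22680&8505&2552&638&137\\
\deg(Z)\geqslant&40320&40320&15120&2240&240
\end{array}
$$
In each column the two bounds contradict each other.
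\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:technical} for $n=1$]
Put $A=A_{\TT}(E)$, and suppose that $\ord_E(\fa)>\mu(A-1)$. Since $\fa$ does not vanish along a divisor, $E$ is exceptional and $A\geqslant2$. Then $2\ord_E(\fa)>\mu A$, so the center of $E$ lies in $N_t$ for some $t<2$. By Lemma~\ref{lemma:codim-2}, its codimension is at least $3$, and hence $A\geqslant3$. Consequently
$$
\frac{3}{2\mu}\ord_E(\fa)-A>\frac{A-3}{2}\geqslant0.
$$
So the center of $E$ lies in $N_{3/2}$, and it is a point $P$ by Lemma~\ref{lemma:finite}. The same inequality shows that every element of $\mathcal{J}(\fa^{3/(2\mu)})$ has order greater than $\frac{A-3}{2}$ along $E$. By Lemma~\ref{lemma:points}, the stalk of this ideal at $P$ is $\mathfrak{m}_P$. The log canonical threshold of $\mathfrak{m}_P$ equals $8$, so
$$
\frac{A}{8}\geqslant\ord_E(\mathfrak{m}_P)>\frac{A-3}{2}.
$$
This gives $A<4$, while the first inequality alone gives $A\geqslant8$. This is absurd.
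\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:technical} for $n>1$]
We argue by induction on $n$, as in \cite{Puk}. Write $\TT^n=\TT'\times\TT$, where $\TT'=\TT^{n-1}$.

Suppose first that $\ord_E$ is trivial on the field $\KK(\TT')$. Let $\KK_1$ be an algebraic closure of this field. Every element of $\Gamma$ extends to a semilinear automorphism of $\KK_1[\Lambda]$, and all such extensions form a full group that preserves $\fa\cdot\KK_1[\Lambda]$. The elements of $V$ remain without common factor in $\KK_1[\Lambda]$, and their exponents lie in a translate of $\mu Q$. Passing to the geometric generic fiber over $\TT'$ changes neither the log discrepancy of $E$ nor the order of $\fa$ along it. So \eqref{equation:canonical} follows from the case $n=1$.

Otherwise, $\ord_E$ restricts to $r\ord_{E'}$ on $\KK(\TT')$, where $r$ is a positive integer and $E'$ is a prime divisor over $\TT'$. Write each $f\in V$ as $\sum_{u\in\Lambda}f_ux^u$ with $f_u\in\KK[\Lambda^{n-1}]$. Let $V'$ be the span of all these coefficients, and let $\fa'$ be the ideal generated by $V'$. Then $\fa'$ is $\Gamma$-invariant, the elements of $V'$ have no common factor, and their exponents lie in a translate of $\mu Q^{n-1}$. Put $\beta=\ord_{E'}(\fa')$. By induction,
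\begin{equation}
\label{equation:base}
\beta\leqslant\mu\big(A_{\TT'}(E')-1\big).
\end{equation}

Let $Y\to\TT'$ be a birational morphism from a smooth variety that contains $E'$ as a divisor. We freely shrink $Y$ around the generic point of $E'$, and let $z$ be an equation of $E'$. Choose $f\in V$ that has a coefficient of order exactly $\beta$ along $E'$, and write $f=z^\beta g$. The restriction of $g$ to $E'\times\TT$ is a non-zero Laurent polynomial over $\KK(E')$ whose exponents lie in a translate of $\mu Q$. By Corollary~\ref{corollary:lct} and inversion of adjunction \cite[Theorem~5.50]{KM}, the pair
$$
\big(Y\times\TT,\ E'\times\TT+\lambda\,\mathrm{div}(g)\big)
$$
is purely log terminal near $E'\times\TT$ for every rational $0<\lambda<1/\mu$. The center of $E$ on $Y\times\TT$ dominates $E'$, so
\begin{equation}
\label{equation:fiber}
\ord_E(g)\leqslant\mu\big(A_{Y\times\TT}(E)-r\big).
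\end{equation}
Finally, $A_{\TT^n}(E)=A_{Y\times\TT}(E)+r\big(A_{\TT'}(E')-1\big)$. Hence \eqref{equation:base} and \eqref{equation:fiber} give
$$
\ord_E(\fa)\leqslant r\beta+\ord_E(g)\leqslant\mu\big(A_{\TT^n}(E)-r\big),
$$
which implies \eqref{equation:canonical}.
\end{proof}

\section{Birational superrigidity}
\label{section:proofs}

The product $X^n$ is a terminal toric Fano variety with anticanonical polytope $Q^n$. Its rays are spanned by the roots of the $n$ summands of $\Lambda^n$. The action of a full group on $\TT^n$ extends to $X^n$.

\begin{proposition}
\label{proposition:canonical}
Let $\mathcal{M}\sim_{\QQ}-\mu K_{X^n}$, with $\mu>0$, be a mobile linear system that is invariant under a full group. Then the pair $(X^n,\frac1\mu\mathcal{M})$ is canonical.
\end{proposition}

\begin{proof}
There are a vector $b\in\Lambda^n_{\QQ}$ and a vector space $V$ of Laurent polynomials with exponents in $\mu Q^n+b$ such that $\mathcal{M}$ consists of the divisors $\mathrm{div}(x^{-b}f)+\mu\,\partial X^n$ with non-zero $f\in V$. The ideal $\fa$ generated by $V$ is the base ideal of $\mathcal{M}$ on $\TT^n$. So $V$ satisfies the assumptions of Theorem~\ref{theorem:technical}.

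Let $E$ be a prime divisor over $X^n$, and let $f\in V$ be general. The log discrepancy of $E$ for our pair is
\begin{equation}
\label{equation:discrepancy}
a(E)-\frac1\mu\big(\ord_E(f)-\langle b,v_E\rangle\big).
\end{equation}
We have to show that it is at least $1$. If $v_E=0$, this is Theorem~\ref{theorem:technical}.

Suppose that $v_E\ne0$. Let $\Delta$ be the Newton polytope of $f$, and put
$$
\psi(v)=\max_{u\in\Delta}\langle b-u,v\rangle.
$$
By Corollary~\ref{corollary:lct}, the number \eqref{equation:discrepancy} is at least $\psi(v_E)/\mu$. For a primitive vector $v$, formula \eqref{equation:discrepancy} shows that $\psi(v)/\mu$ is the log discrepancy of the toric divisor defined by $v$. Hence the convex function $\psi$ is $W^n$-invariant. Moreover, $\psi(\alpha)=\mu$ for every root $\alpha$, because $\mathcal{M}$ has no fixed components.

Some component of $v_E$ in $\Lambda^n$ is non-zero. Averaging over the Weyl groups of the other summands and applying Lemma~\ref{lemma:lattice}(iii), we find a root in the convex hull of the orbit $W^nv_E$. Therefore $\psi(v_E)\geqslant\mu$, as required.
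\end{proof}

\begin{proof}[Proof of Theorems A and C]
Theorem~A corresponds to $n=1$. Put $\KK=\overline{\Bbbk}$, and let $U$ be a $T$-torsor. A choice of a point in $U(\KK)$ identifies $U_{\KK}$ with $\TT^n$. The Galois group then acts on $\KK[\Lambda^n]$ by semilinear automorphisms, whose linear parts form the splitting group of $T$. This group preserves the fan of $X^n$, so the projective variety $X^n$ descends to a terminal Fano variety $X_U\supset U$ over $\Bbbk$.

The components of the boundary generate $\mathrm{Cl}(X^n)$, and the Galois group permutes them transitively. Hence $\mathrm{rk}\,\mathrm{Cl}(X_U)=1$. Any linear system defined over $\Bbbk$ is invariant under the preimage of $W^n$ in the Galois group, which is a full group. So $X_U$ is birationally superrigid by Proposition~\ref{proposition:canonical} and Lemma~\ref{lemma:NF}.
\end{proof}

\begin{proof}[Proof of Corollary B]
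Assertion (1) follows from Proposition~\ref{proposition:canonical} and the last part of Lemma~\ref{lemma:NF}.

Let $U\dasharrow U'$ be a birational map to a torsor under a torus $T'$. Choose a smooth projective equivariant compactification of $U'$, see \cite{CTHS}, and run the Minimal Model Program over $\Bbbk$. Its steps are $T'$-equivariant, so they do not affect the open orbit. We arrive at a Mori fiber space $X'\supset U'$ that is toric over $\overline{\Bbbk}$. By Theorem~A, the induced map $X_U\dasharrow X'$ is an isomorphism. The complement $X'\setminus U'$ is an anticanonical divisor, and $X_U\setminus U$ is the only such divisor on $X_U$ by \eqref{equation:h0}. So our map restricts to an isomorphism $U\to U'$.

Invertible functions on a split torus are scalar multiples of characters. Thus an isomorphism between the underlying varieties of two tori is a group isomorphism followed by a translation. This completes the proof of (2). Since $W$ acts absolutely irreducibly on $\Lambda_{\QQ}$, the automorphism group of the algebraic group $T$ is $\{\pm1\}$, and (3) follows.
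\end{proof}

\begin{proof}[Proof of Theorem D]
The group $G$ is full, and it permutes the boundary components of $X$ transitively. So the first assertion follows from Proposition~\ref{proposition:canonical} and Lemma~\ref{lemma:NF}.

By \eqref{equation:h0}, every automorphism of $X$ preserves $\TT$, and its linear part permutes the roots. Hence $\mathrm{Aut}(X)=\TT\rtimes W$. By the first assertion, this group contains the normalizer of $W$ in $\mathrm{Bir}(X)$. If $\tau\in\TT$ normalizes $W$, then $\tau w\tau^{-1}w^{-1}\in\TT\cap W=\{1\}$ for all $w\in W$. So $\tau$ is fixed by $W$. The vectors $u-w(u)$ with $u\in\Lambda$ and $w\in W$ include all the roots, and therefore generate $\Lambda$. This forces $\tau=1$.
\end{proof}

\begin{proof}[Proof of Corollary E]
Regard $\TT$ as a maximal torus of the group $\mathrm{E}_8$, and let $\chi$ be a birational selfmap of this group that commutes with conjugation. Then $\chi$ is an isomorphism between two dense open subsets that are stable under conjugation. Both of them meet $\TT$, since the union of the conjugates of $\TT$ is dense. The torus $\TT$ is its own centralizer, so $\chi$ restricts to a birational selfmap of $\TT$ that commutes with $W$. By Theorem~D, this restriction lies in the center $\{\pm1\}$ of $W$. Hence $\chi$ agrees with the identity or with the inversion on a dense subset of the group.
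\end{proof}

\begin{thebibliography}{99}

\bibitem{BG}
R.~Bieri, J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984), 168--195.

\bibitem{Bou}
N.~Bourbaki, \emph{Lie groups and Lie algebras. Chapters 4--6}, Springer, 2002.

\bibitem{CDK}
I.~Cheltsov, A.~Dubouloz, T.~Kishimoto, \emph{Toric $G$-solid Fano threefolds}, Selecta Math. \textbf{29} (2023).

\bibitem{CMS}
I.~Cheltsov, F.~Mangolte, C.~Shramov, \emph{On $G$-birational rigidity of projective spaces}, arXiv preprint, 2026.

\bibitem{CS}
I.~Cheltsov, C.~Shramov, \emph{Cremona groups and the icosahedron}, CRC Press, 2016.

\bibitem{CTHS}
J.-L.~Colliot-Th\'el\`ene, D.~Harari, A.~Skorobogatov, \emph{Compactification \'equivariante d'un tore (d'apr\`es Brylinski et K\"unnemann)}, Expo. Math. \textbf{23} (2005), 161--170.

\bibitem{CTS}
J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{La $R$-\'equivalence sur les tores}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 175--229.

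\bibitem{CK}
A.~Cortella, B.~Kunyavskii, \emph{Rationality problem for generic tori in simple groups}, J. Algebra \textbf{225} (2000), 771--793.

\bibitem{Corti}
A.~Corti, \emph{Singularities of linear systems and $3$-fold birational geometry}, in: Explicit birational geometry of $3$-folds, Cambridge University Press, 2000, 259--312.

\bibitem{dFEM}
T.~de~Fernex, L.~Ein, M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem{EL}
L.~Ein, R.~Lazarsfeld, \emph{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. \textbf{10} (1997), 243--258.

\bibitem{Fujino}
O.~Fujino, \emph{Multiplication maps and vanishing theorems for toric varieties}, Math. Z. \textbf{257} (2007), 631--641.

\bibitem{Fulton}
W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

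\bibitem{HY}
A.~Hoshi, A.~Yamasaki, \emph{Rationality problem for algebraic tori}, Mem. Amer. Math. Soc. \textbf{248} (2017).

\bibitem{Isk}
V.~Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996), 585--652.

\bibitem{JKZ}
F.~Jouve, E.~Kowalski, D.~Zywina, \emph{An explicit integral polynomial whose splitting field has Galois group $W(\mathrm{E}_8)$}, J. Th\'eor. Nombres Bordeaux \textbf{20} (2008), 761--782.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Birational rigidity of Fano varieties and field extensions}, Proc. Steklov Inst. Math. \textbf{264} (2009), 96--101.

\bibitem{KM}
J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Kun}
B.~Kunyavskii, \emph{Three-dimensional algebraic tori}, Selecta Math. Soviet. \textbf{9} (1990), 1--21.

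\bibitem{Laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{Lemire}
N.~Lemire, \emph{Demazure models of algebraic tori in dimension $4$}, arXiv:2609.30482.

\bibitem{LPR}
N.~Lemire, V.~Popov, Z.~Reichstein, \emph{Cayley groups}, J. Amer. Math. Soc. \textbf{19} (2006), 921--967.

\bibitem{Puk}
A.~Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. \textbf{69} (2005), 1225--1255.

\bibitem{Vos}
V.~Voskresenskii, \emph{Algebraic groups and their birational invariants}, American Mathematical Society, 1998.

\bibitem{Zhuang}
Z.~Zhuang, \emph{Birational superrigidity and $K$-stability of Fano complete intersections of index $1$}, Duke Math. J. \textbf{169} (2020), 2205--2229.

\end{thebibliography}

\end{document}
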